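\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cube}{\{\pm1\}^N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\cl}[1]{\mathrm{#1}}
\newcommand{\almost}[1]{\text{\rm almost-}\mathrm{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\Large\bf Bounded Independence Fools Quantum Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns quantum proof systems in which the verifier queries a random
oracle and the prover knows the entire oracle. It is proved that, in every
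quantum interactive proof system, the oracle can be replaced by a $k$-wise
independent function with almost no change in the expected maximum acceptance
probability. The parameter $k$ is polynomial in the number of queries and the
amount of communication, whatever the number of rounds. It follows that
$\almost{QMA}=\cl{QAM}$, which answers a question asked by Marriott and Watrous
in 2005, and that $\almost{IP}=\almost{QIP}=\cl{PSPACE}$. It is then proved that
polylogarithmic independence fools constant-depth circuits whose gates are
arbitrary quantum interactive proof systems. This extends Braverman's theorem on
$\cl{AC}^0$ to quantum proofs, and implies that a random oracle adds no
languages to the $\cl{QMA}$ hierarchy.
\end{abstract}

\section{Introduction}

A random oracle is an exponentially long string of coin-flips to which a
polynomial-time machine has query access. For a relativizable class
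$\mathcal{C}$, one writes almost-$\mathcal{C}$ for the class of languages that
lie in $\mathcal{C}^O$ with probability one over a random oracle $O$. Bennett
and Gill \cite{BG81} showed that $\almost{P}=\cl{BPP}$. Proof systems are harder
to analyze, because the prover may search the whole oracle before choosing what
to say. Nisan and Wigderson \cite{NW94} overcame this difficulty with a
pseudorandom generator for constant-depth circuits, and obtained
$\almost{NP}=\cl{AM}$ and $\almost{PH}=\cl{PH}$. Bazzi \cite{Baz09} for depth
two, and Braverman \cite{Bra10} for every constant depth, later proved that any
distribution with polylogarithmic independence serves as such a generator.

Marriott and Watrous \cite{MW05} introduced quantum Arthur-Merlin games. In the
two-message case, which defines $\cl{QAM}$, Arthur sends random bits and Merlin
replies with a quantum state. Their paper ends by asking whether
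$\almost{QMA}=\cl{QAM}$. Much has since been learned about the neighboring
questions. Three-message games characterize $\cl{PSPACE}$ \cite{JJUW11}, as do
two-message games in which Arthur's coins are halves of EPR pairs \cite{Liu26},
and there is an oracle placing $\cl{BQP}$ outside $\cl{PH}$ \cite{RT22}. To our
knowledge the question about random oracles has remained open.

The standard tools do not answer it. A $q$-query quantum algorithm cannot
distinguish a random function from a $2q$-wise independent one \cite{Zha12},
because its acceptance probability is a polynomial of degree $2q$
\cite{BBCMW01}. A maximum over witnesses is not such a polynomial. By
\cite{RT22}, a quantum verifier cannot in general be replaced by a small
constant-depth circuit either. The trace argument of \cite{MW05} does give a
polynomial, but one that can be exponentially large on oracles where Merlin
succeeds. This is enough when a uniform oracle is rejected with overwhelming
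probability, as in the lower bounds of \cite{DGRT22}. It is not enough when the
verifier errs on one oracle in a hundred.

Our first result (Theorem~\ref{thm:qip}) applies to every quantum interactive
proof system. Suppose the verifier makes $q$ queries and exchanges $c$ qubits
with a prover who knows the oracle. If
\[
k\geq C\,q^3\,\varepsilon^{-3/2}\,\bigl(c+\log(1/\delta)\bigr)^{5/2}
\]
for a universal constant $C$, then replacing the uniform oracle by any $k$-wise
independent one changes the expected maximum acceptance probability by at most a
factor $1+\varepsilon$ and an additive term $\delta$. The bound does not depend
on the number of rounds or the length of the oracle. An exponentially small
soundness error remains exponentially small, even though the prover is given the
key of the hash function that replaces the oracle. The equality
$\almost{QMA}=\cl{QAM}$ follows, as does
$\almost{IP}=\almost{QIP}=\cl{PSPACE}$. The latter may be compared with the
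theorem of \cite{CCG+94} that $\cl{IP}^O\neq\cl{PSPACE}^O$ for a random oracle.

Our second result (Theorem~\ref{thm:circuit}) allows proof systems to query the
outcomes of other proof systems. We consider constant-depth circuits of
quasipolynomial size in which every gate is a quantum interactive proof system
of polylogarithmic cost. These include all $\cl{AC}^0$ circuits. We show that
the value of such a circuit is approximated by one polynomial of polylogarithmic
degree, simultaneously under all distributions of polylogarithmic independence,
with a failure probability that is exponentially small in a power of the degree.
This gives counterparts for quantum proofs of the theorems of Linial, Mansour,
and Nisan \cite{LMN93} and of Braverman. Our exponents are worse than theirs,
and our dependence on the accuracy is polynomial rather than polylogarithmic. As
an application we obtain $\almost{QMAH}=\cl{QMAH}$ for the hierarchy
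$\cl{QMA}^{\cl{QMA}^{\cdots}}$, with promise oracles treated as in
Definition~\ref{def:qmah}.

Both proofs use the fact that an optimal prover, and a certificate of its
optimality, are described by positive semidefinite matrices. These matrices are
arbitrary functions of the oracle. We apply a little noise to them and discard
the Fourier coefficients of high degree. Linear constraints survive this
operation exactly, and positivity survives it up to an exponentially small
error. For circuits we must also show that provers can be chosen whose queries
are stable under noise at all but an exponentially small fraction of inputs.
This is done with a switching lemma and an entropy bonus for the prover.

Several ingredients have precedents. Truncating a Fourier expansion in order to
move a semidefinite solution from one distribution to another is the idea of
pseudo-calibration \cite{BHK+16}. Lee, Raghavendra, and Steurer \cite{LRS15}
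approximated positive semidefinite functions by low-degree squares in order to
bound the size of semidefinite relaxations. Kothari and Lin \cite{KL26} recently
obtained exponential bounds of that kind by factorizing a noisy positive
semidefinite function and controlling the high-degree part of the factor. Our
Theorem~\ref{thm:positive} is a tool of the same type, and we claim no priority
for the idea; we prove the form that we need. Aaronson, Ingram, and Kretschmer
\cite{AIK22} showed that random restrictions turn $\cl{QMA}$ verifiers into
approximate DNF formulas, and Agarwal and Ben-David \cite{AB24} proved a
switching lemma with exponentially small error for quantum algorithms.
Lemma~\ref{lem:switch} builds on both ideas.

\subsection*{Organization of the paper}

Section~\ref{sec:background} fixes notation and collects known facts.
Section~\ref{sec:positive} proves the approximation theorem for positive
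semidefinite functions. Section~\ref{sec:qip} treats a single proof system and
answers the question of Marriott and Watrous. Section~\ref{sec:qmah} treats
circuits and the $\cl{QMA}$ hierarchy, and Section~\ref{sec:open} lists some
open problems.

\section{Background Information}
\label{sec:background}

\subsection*{Functions on the cube}

Expectations and probabilities over $\cube$ are uniform unless a distribution is
indicated. For a function $A$ from $\cube$ to complex matrices of a fixed size,
possibly rectangular, let
\[
\|A\|_p=\bigl(\E_x\|A(x)\|_p^p\bigr)^{1/p},
\]
where the inner norm is the Schatten norm. Vectors are matrices with one column,
and $\ip{A}{B}=\tr(A^\dagger B)$. The degree of $A$ is the degree of its
multilinear expansion, and $A^{\leq d}$ is the part of that expansion of degree
at most $d$.

For $\rho\in\mathbb{C}$, the operator $T_\rho$ multiplies each monomial of
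degree $j$ by $\rho^j$. If $\rho\in[0,1]$, then $T_\rho A(x)=\E_yA(y)$, where
$y$ is obtained from $x$ by resampling each coordinate with probability
$1-\rho$. In this case $T_\rho$ preserves positive semidefiniteness and does not
increase $\|\cdot\|_p$.

A distribution $\mu$ on $\cube$ is \emph{$k$-wise independent} if any $k$
coordinates are uniformly distributed. Polynomials of degree at most $k$ then
have the same expectation under $\mu$ as under the uniform distribution. In
particular,
\begin{equation}\label{eq:l2}
\E_{x\sim\mu}\|A(x)\|_2^2=\|A\|_2^2\qquad\text{whenever }\deg A\leq k/2.
\end{equation}

\begin{lemma}\label{lem:extrapolate}
Let $r\geq1$, $\varepsilon\in(0,1]$, and $\gamma=\varepsilon/(4r^2)$. There is a
probability measure $\nu$ on $[0,1-\gamma]$ such that
$|f(1)|\leq(1+\varepsilon)\int|f|\,d\nu$ for every real univariate polynomial
$f$ of degree at most $r$.
\end{lemma}

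\begin{proof}
Markov's inequality for polynomials gives
$\max_{[0,1]}|f'|\leq2r^2\max_{[0,1]}|f|$. Hence
$(1-\varepsilon/2)\max_{[0,1]}|f|\leq\max_{[0,1-\gamma]}|f|$. By the Hahn--Banach
theorem, evaluation at $1$ is represented by a signed measure on $[0,1-\gamma]$
of total variation at most $1+\varepsilon$. Normalize its absolute value.
\end{proof}

A \emph{$\lambda$-restriction} leaves each variable free with probability
$\lambda$ and assigns it a uniform value otherwise. H{\aa}stad's switching lemma
\cite{Has86} states that a DNF formula of width $\ell$, with any number of
terms, has decision tree depth at least $t$ after a $\lambda$-restriction with
probability at most $(5\lambda\ell)^t$.

\subsection*{Quantum interactive proofs}

An oracle is a list $u=(u_1,\ldots,u_M)$ of complex numbers of modulus one. A
query applies $\sum_{j=0}^Mu_j|j\rangle\langle j|$ or its inverse, where
$u_0=1$. The usual oracles have $u_j=\pm1$. A \emph{$(q,c)$-verifier} makes
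$q\geq1$ queries and exchanges a total of $c\geq1$ qubits with a prover, in any
number of messages, and then accepts or rejects. Its time and memory are
unrestricted, and we take it to be unitary up to its final measurement.

\begin{prop}[\cite{GW07}]\label{prop:gw}
Fix the lengths of the messages and let $D=2^c$. There is a real subspace
$\mathcal{V}$ of the Hermitian $D\times D$ matrices, containing $I$, with the
following properties. Every prover is represented by an element of the set
$\mathcal{X}$ of density matrices in $\mathcal{V}$. Every $X\in\mathcal{X}$
represents a prover given by at most $c+1$ isometries, with private memory of
dimension $D$. For any verifier, the probability of each measurement outcome is
linear in $X$.
\end{prop}

Here $X$ is the normalized Choi representation of the prover, and $\mathcal{V}$
is defined by the partial trace constraints of \cite{GW07}. We call the elements
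of $\mathcal{X}$ \emph{strategies}. Let $p_X(u)$ be the acceptance probability
and let
\[
\omega(u)=\max_{X\in\mathcal{X}}p_X(u)
\]
be the \emph{value}. The maximum is taken separately for each oracle. For
$x\in\cube$, the function $p_X(x)$ has degree at most $2q$ \cite{BBCMW01}.

The functional $X\mapsto\omega(u)\tr X-p_X(u)$ is nonnegative on the positive
semidefinite elements of $\mathcal{V}$, and $\mathcal{V}$ contains the positive
definite matrix $I$. By semidefinite programming duality there is a matrix
$Y(u)$ with
\begin{equation}\label{eq:dual}
Y(u)\succeq0,\qquad \ip{Y(u)}{X}=\omega(u)-p_X(u)\quad\text{for all }X\in\mathcal{X}.
\end{equation}
Taking $X=I/D$ shows that $\tr Y(u)\leq D$.

We also use the hybrid argument of \cite{BBBV97}. Let $w_j(X,u)$ be the
probability that a uniformly chosen one of the $q$ queries is made to position
$j$. The probability vector $w(X,u)$ is linear in $X$. For a second oracle $u'$
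put
\[
\Delta=\sum_jw_j(X,u)\,|u_j-u'_j|^2 .
\]
The final states $\psi$ and $\psi'$ of the two interactions satisfy
\begin{equation}\label{eq:hybrid}
\psi-\psi'=v_1+\cdots+v_q,\qquad \|v_1\|^2+\cdots+\|v_q\|^2=q\Delta .
\end{equation}
The vector $v_t$ is obtained by using $u$ before query $t$, the difference of
the two query operators at query $t$, and $u'$ afterward. Thus
$\|\psi-\psi'\|\leq q\sqrt\Delta$, and the same bound holds at every earlier
time. In particular,
\begin{equation}\label{eq:bbbv}
|p_X(u)-p_X(u')|\leq q\sqrt\Delta,\qquad
\|w(X,u)-w(X,u')\|_1\leq2q\sqrt\Delta .
\end{equation}

\section{Positive Semidefinite Functions}
\label{sec:positive}

This section shows that a positive semidefinite function, after a small amount
of noise, is exponentially close to a positive semidefinite polynomial of low
degree. Two lemmas are needed. The first says that the variance of a random
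positive semidefinite matrix is smaller than its square by a constant factor, in
a suitable norm.

\begin{lemma}\label{lem:variance}
Let $A$ be a random positive semidefinite matrix, $B=\E A$, and $V=\E A^2-B^2$.
Then $V\succeq0$ and $\tr V^2\leq\frac14\E\tr A^4$.
\end{lemma}

\begin{proof}
We have $V=\E(A-B)^2\succeq0$. An inequality $\sum_if_i(v)g_i(a)\geq0$ that
holds for all $v,a\geq0$ implies $\sum_i\tr(f_i(V)g_i(A))\geq0$. Indeed, the
trace is a sum of the scalar expression over pairs of eigenvalues, weighted by
squared overlaps of eigenvectors. The arithmetic-geometric mean inequality gives
\[
va^2\leq\tfrac16a^4+v^{3/2}a,\qquad v^{3/2}b\leq vb^2+\tfrac14v^2 .
\]
Therefore
\[
\tr V^2+\tr(VB^2)=\E\tr(VA^2)\leq\tfrac16\E\tr A^4+\tr(V^{3/2}B)
\leq\tfrac16\E\tr A^4+\tr(VB^2)+\tfrac14\tr V^2 ,
\]
and so $\tr V^2\leq\frac29\E\tr A^4$.
\end{proof}

The second lemma approximates a noisy function in the $4$-norm. Its proof
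follows the complex-analytic method of \cite{MN14,EI20}, and the domain that
appears is the one found by Weissler \cite{Wei79} for scalar functions.

\begin{lemma}\label{lem:l4}
For every matrix-valued $A$, every $\sigma\in[0,1)$, and every integer $r\geq0$,
there is a polynomial $C$ of degree at most $r$ with
$\|T_\sigma A-C\|_4\leq\exp\bigl(-r(1-\sigma)^{3/2}/2\bigr)\|A\|_4$.
\end{lemma}

\begin{proof}
Let $\Omega=\{z\in\mathbb{C}:|1-z^2|<2(1-|z|^2)\}$. We first show that $T_z$
does not increase $\|\cdot\|_4$ when $z\in\Omega$. It acts one coordinate at a
time, so it suffices to consider one variable $x_1=\pm1$. For matrices $E$ and
$F$,
\[
\E\|E+zx_1F\|_4^4=\|E\|_4^4+|z|^4\|F\|_4^4+2|z|^2a+2\operatorname{Re}(z^2b),
\]
where $a=\|E^\dagger F\|_2^2+\|FE^\dagger\|_2^2$ and
$b=\tr(E^\dagger F)^2=\tr(FE^\dagger)^2$. By Cauchy--Schwarz, $2|b|\leq a$. The
value at $1$ therefore exceeds the value at $z$ by at least
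$2(1-|z|^2)a-|1-z^2|a\geq0$.

The map $z\mapsto\zeta=(1-z)/(1+z)$ takes $\Omega$ onto the sector
$|\arg\zeta|<\pi/3$. Hence $m(z)=(1-\zeta^{3/2})/(1+\zeta^{3/2})$ maps $\Omega$
conformally onto the unit disc, with $m(0)=0$. Let $\Lambda$ be a linear
functional of norm at most one with respect to $\|\cdot\|_4$ that vanishes on
polynomials of degree at most $r$. The function $z\mapsto\Lambda(T_zA)$ is
bounded by $\|A\|_4$ on $\Omega$ and has a zero of order greater than $r$ at
$0$. The Schwarz lemma gives $|\Lambda(T_\sigma A)|\leq|m(\sigma)|^r\|A\|_4$. At
$z=\sigma$ we have $(1-\sigma)/2\leq\zeta\leq1$, so
\[
0\leq m(\sigma)\leq\exp(-2\zeta^{3/2})\leq\exp\bigl(-(1-\sigma)^{3/2}/2\bigr).
\]
The Hahn--Banach theorem completes the proof.
\end{proof}

\begin{theorem}\label{thm:positive}
There is a universal constant $C_0$ for which the following holds. Let $g$ be a
function from $\cube$ to positive semidefinite matrices, let $\gamma\in(0,1]$
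and $\delta\in(0,1/2]$, and let
\[
d\geq C_0\,\gamma^{-3/2}\log^{5/2}(1/\delta).
\]
For every $\rho\in[0,1-\gamma]$ there is a polynomial $Q$ of degree at most $d$
such that $Q(x)\succeq0$ for all $x$ and $\|T_\rho g-Q\|_2\leq\delta\|g\|_2$.
\end{theorem}

\begin{proof}
Let $L=\lceil\log_2(2/\delta)\rceil$ and $\sigma=\rho^{1/L}$, so that
$\sigma\leq1-\gamma/L$. Starting from $g_0=g$, define
\[
A_j=\sqrt{g_j},\qquad B_j=T_\sigma A_j,\qquad g_{j+1}=T_\sigma g_j-B_j^2 .
\]
Apply Lemma~\ref{lem:variance} at each $x$ to the random matrix $A_j(y)$, where
$y$ is a noisy copy of $x$. This shows that $g_{j+1}(x)\succeq0$ and, after
averaging over $x$, that $\|g_{j+1}\|_2\leq\frac12\|g_j\|_2$. Unwinding the
definitions gives
\[
T_\rho g=\sum_{j=0}^{L-1}T_\sigma^{L-1-j}(B_j^2)+g_L .
\]
By Lemma~\ref{lem:l4} there are polynomials $C_j$ of degree
$O\bigl((L/\gamma)^{3/2}\log(1/\delta)\bigr)$ with
$\|B_j-C_j\|_4\leq(\delta/12)\|A_j\|_4$. As $\|A_j\|_4^2=\|g_j\|_2$, H\"older's
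inequality gives
\[
\|B_j^2-C_jC_j^\dagger\|_2\leq\|B_j-C_j\|_4\bigl(\|B_j\|_4+\|C_j\|_4\bigr)
\leq\tfrac\delta4\,2^{-j}\|g\|_2 .
\]
The polynomial $Q=\sum_jT_\sigma^{L-1-j}(C_jC_j^\dagger)$ is positive
semidefinite everywhere and has the stated degree. Its distance from $T_\rho g$
is at most $(\delta/2+2^{-L})\|g\|_2\leq\delta\|g\|_2$.
\end{proof}

\begin{cor}\label{cor:positive}
In the setting of Theorem~\ref{thm:positive}, let $\eta(x)$ be the least
nonnegative number with $(T_\rho g)^{\leq d}(x)\succeq-\eta(x)I$. If $\mu$ is
$2d$-wise independent, then $\E_\mu\eta^2\leq\delta^2\|g\|_2^2$.
\end{cor}

\begin{proof}
Truncation is an orthogonal projection that fixes $Q$, so
$A=(T_\rho g)^{\leq d}-Q$ has $\|A\|_2\leq\delta\|g\|_2$. We have
$\eta(x)\leq\|A(x)\|_2$, and \eqref{eq:l2} applies to $A$.
\end{proof}

\section{QIP}
\label{sec:qip}

\begin{theorem}\label{thm:qip}
There is a universal constant $C$ for which the following holds. Let $\omega$ be
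the value of a $(q,c)$-verifier with oracle $x\in\cube$, and let
$\varepsilon,\delta\in(0,1]$. If $\mu$ is $k$-wise independent with
$k\geq C\,q^3\varepsilon^{-3/2}(c+\log(1/\delta))^{5/2}$, then
\[
\E_\mu\,\omega\leq(1+\varepsilon)\,\E\,\omega+\delta
\qquad\text{and}\qquad
\E\,\omega\leq(1+\varepsilon)\,\E_\mu\,\omega+\delta .
\]
\end{theorem}

\begin{proof}
Take $\gamma$ and $\nu$ from Lemma~\ref{lem:extrapolate} with $r=2q$, and let
$K=\int T_\rho\,d\nu(\rho)$. For a fixed strategy $X$ and point $x$, the
polynomial $\rho\mapsto T_\rho p_X(x)$ has degree at most $2q$ and is
nonnegative on $[0,1]$. Hence
\begin{equation}\label{eq:robust}
p_X(x)\leq(1+\varepsilon)\,(Kp_X)(x).
\end{equation}
Let $\delta'=\delta/(2D)$, and choose an integer $d$ with $2q\leq d\leq k/2$
that meets the bound of Theorem~\ref{thm:positive} for $\gamma$ and $\delta'$.
We can write $K=T_{1-\gamma}K'$ with $K'$ an average of noise operators.
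Corollary~\ref{cor:positive} therefore applies with $K$ in place of $T_\rho$.

To prove the first inequality, let $Y(x)$ be as in \eqref{eq:dual}, so that
$\|Y\|_2\leq D$. Then $(KY)^{\leq d}(x)\succeq-\eta(x)I$ with
$\E_\mu\eta\leq\delta'D$. For every fixed strategy $X$, apply $K$ and truncation
to \eqref{eq:dual}. Since $\deg p_X\leq d$, we get
\[
(K\omega)^{\leq d}(x)-(Kp_X)(x)=\ip{(KY)^{\leq d}(x)}{X}\geq-\eta(x).
\]
This holds for all $X$ and $x$, so \eqref{eq:robust} gives
$\omega(x)\leq(1+\varepsilon)\bigl((K\omega)^{\leq d}(x)+\eta(x)\bigr)$. The
polynomial $(K\omega)^{\leq d}$ has expectation $\E\,\omega$ under $\mu$, and the
first inequality follows.

To prove the second, choose an optimal strategy $X(x)$ for each $x$, and let
$Z=(KX)^{\leq d}$. Every $Z(x)$ lies in $\mathcal{V}$ and has trace one. Also
$Z(x)\succeq-\eta'(x)I$ with $\E_\mu\eta'\leq\delta'$. Thus
$(Z+\eta'I)/(1+\eta'D)$ is a strategy at every point. Let $R(x)\in\mathcal{V}$
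be determined by $\ip{R(x)}{X'}=p_{X'}(x)$ for all strategies $X'$. Since the
strategies span $\mathcal{V}$, the function $R$ has degree at most $2q$. As
$\ip{R(x)}{I}\geq0$, we have
\[
\ip{R(x)}{Z(x)}\leq\omega(x)+\eta'(x)D .
\]
The left side has degree at most $k$, and $K$ is self-adjoint. Using
\eqref{eq:robust} with the strategy $X(x)$ at the point $x$, we obtain
\[
\E_\mu\ip{R}{Z}=\E\ip{R}{Z}=\E\ip{KR}{X}\geq\frac{\E\,\omega}{1+\varepsilon}.
\]
Therefore $\E\,\omega\leq(1+\varepsilon)(\E_\mu\,\omega+\delta'D)$, as required.
\end{proof}

\subsection*{Applications to random oracles}

In relativized classes, the verifier is a polynomial-time generated family of
circuits that may query the oracle in superposition. A language is in $\cl{QAM}$
if it has a polynomial-time game in which Arthur sends random bits, Merlin sends
a quantum state, and the value averaged over Arthur's bits is at least $2/3$ on
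members and at most $1/3$ on nonmembers. Any constant gap can be amplified to
exponentially small error \cite[Theorem 4.2]{MW05}.

\begin{theorem}\label{thm:almost}
$\almost{QMA}=\cl{QAM}$.
\end{theorem}

\begin{proof}
Let $L\in\almost{QMA}$. There are countably many verifiers, so one of them is
correct for $L$ on a set of oracles of positive measure. By the Lebesgue density
theorem, this set has measure at least $0.99$ conditioned on the values of the
oracle at some finite set of strings. Build those values into the verifier. For
each input we then have $\E\,\omega\geq0.66$ if the input is in $L$, and
$\E\,\omega\leq0.35$ otherwise.

On inputs of length $n$, both $q$ and $c$ are polynomial in $n$, and all queries
have length less than some polynomial $m$. Theorem~\ref{thm:qip} with
$\varepsilon=\delta=0.01$ gives a polynomial $k$. Identify the possible queries
with distinct elements of $\mathbb{F}_{2^m}$. Arthur sends the coefficients of a
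random polynomial of degree less than $k$ over this field. He then runs the
verifier on Merlin's message, and answers each query with the first bit of the
polynomial's value. This oracle is $k$-wise independent. The value of the game
is therefore at least $0.6$ for inputs in $L$ and at most $0.4$ for other
inputs, so $L\in\cl{QAM}$.

Conversely, let $L\in\cl{QAM}$ with error at most $2^{-2n}$. A $\cl{QMA}$
verifier can read Arthur's random bits from the oracle. By Markov's inequality,
it violates its $2/3$ or $1/3$ bound on a given input of length $n$ with
probability at most $3\cdot2^{-2n}$. The sum over all inputs converges. With
probability one there are only finitely many violations, and these can be
corrected by a table.
\end{proof}

\begin{theorem}
$\almost{IP}=\almost{QIP}=\cl{PSPACE}$.
\end{theorem}

\begin{proof}
The first two paragraphs of the preceding proof apply to interactive verifiers,
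with the coefficients sent as an initial message. Thus
$\almost{QIP}\subseteq\cl{QIP}$, and $\cl{QIP}=\cl{PSPACE}$ by \cite{JJUW11}. In
the other direction,
$\cl{PSPACE}=\cl{IP}\subseteq\almost{IP}\subseteq\almost{QIP}$ by \cite{Sha92}.
\end{proof}

\section{QMAH}
\label{sec:qmah}

We now allow a verifier to query the outcomes of other proof systems. Such a
system may have a value between $1/3$ and $2/3$, and in that case we let it
return an intermediate phase. Define
\[
\phi(t)=\exp\bigl(i\pi\min\{1,\max\{0,3t-1\}\}\bigr).
\]
Then $\phi(t)=1$ for $t\leq1/3$, $\phi(t)=-1$ for $t\geq2/3$, and
$|\phi(t)-\phi(t')|\leq10|t-t'|$.

\begin{definition}
A \emph{$(q,c)$-proof circuit} is a directed acyclic graph whose sources are the
inputs $x_1,\ldots,x_N$ and whose other nodes, called gates, are labeled by
$(q,c)$-verifiers. Each node $j$ carries a number $u_j(x)$ of modulus one. An
input carries its value. The oracle of a gate $G$ is the list $u(x)$ of numbers
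carried by its predecessors. We write $\omega_G(x)$ for the value of its
verifier on that oracle, and $G$ carries $u_G(x)=\phi(\omega_G(x))$. The size
$S$ is the number of nodes, which we assume is at least $3$.
\end{definition}

An OR gate is a special case, in which Merlin names a true predecessor, and so
is a NOT gate. Proof circuits therefore include $\cl{AC}^0$ circuits. Below,
$\mathrm{poly}_h$ denotes a polynomial that depends only on the depth $h$.

\begin{theorem}\label{thm:circuit}
Let $G$ be a gate in a $(q,c)$-proof circuit of size $S$ and depth $h$, and let
$\varepsilon,\delta\in(0,1)$. There are an integer
$d\leq\mathrm{poly}_h(q,c,\log(S/\delta),1/\varepsilon)$ and a real polynomial
$P$ of degree at most $d$ such that every $2d$-wise independent distribution
$\mu$ satisfies
\[
\Pr_{x\sim\mu}\bigl[\,|\omega_G(x)-P(x)|>\varepsilon\,\bigr]\leq\delta
\qquad\text{and}\qquad
|\E_\mu\,\omega_G-\E\,\omega_G|\leq\varepsilon+2\sqrt\delta .
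\]
\end{theorem}

Theorem~\ref{thm:qip} cannot simply be iterated. It controls each gate on
average, whereas a prover can direct the verifier to the rare gates that are
badly approximated. We will need every gate to be controlled at once.

\subsection*{Stability under the uniform distribution}

Call $f:\cube\to[0,2]$ \emph{$(\Lambda,\varepsilon)$-witnessed} if for every $x$
there are weights $W_i\geq0$ with $\sum_iW_i\leq1$ such that
\[
f(y)\geq f(x)-\varepsilon-\Lambda\sum_{i:\,y_i\neq x_i}W_i\qquad\text{for all }y.
\]
In the next lemma and in the proof that follows it, $x$ is uniform in the
subcube left free by the restriction. Decision trees have numbers at their
leaves.

\begin{lemma}\label{lem:switch}
Let $f$ be $(\Lambda,\varepsilon)$-witnessed, with $\varepsilon\leq1\leq\Lambda$,
and let $\ell\geq1$ be an integer. For $\lambda=\varepsilon/(10\Lambda\ell^2)$,
one can assign to each $\lambda$-restriction a decision tree $\tau$ of depth at
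most $3\ell/\varepsilon$ such that
$\Pr[\,|f(x)-\tau(x)|>3\varepsilon\,]\leq6\cdot2^{-\ell}/\varepsilon$.
\end{lemma}

\begin{proof}
First apply a $\lambda_1$-restriction with
$\lambda_1=\varepsilon/(\Lambda\ell)$. Its free set $J$ is independent of $x$.
Fix $x$ with its weights $W_i$, and let
$Z=\sum_{i\in J}\min\{1,W_i/\lambda_1\}$. Since $2^z\leq1+z$ on $[0,1]$, we have
$\E\,2^Z\leq\exp(\sum_iW_i)\leq3$. So $Z\leq\ell$ except with probability
$3\cdot2^{-\ell}$. When $Z\leq\ell$, at most $\ell$ elements of $J$ have
$W_i\geq\lambda_1$, and the other elements have total weight at most
$\varepsilon/\Lambda$. Fixing the former to their values in $x$ then forces
$f\geq f(x)-2\varepsilon$ on the subcube.

For each multiple $\theta$ of $\varepsilon$ in $[0,2]$, let $F_\theta$ be the
disjunction of all terms of width at most $\ell$ that force $f\geq\theta$ on the
subcube. These formulas depend only on the restriction. If $Z\leq\ell$, the
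largest $\theta$ for which $F_\theta(x)$ is true lies in
$[f(x)-3\varepsilon,f(x)]$. Now apply a further $1/(10\ell)$-restriction. By the
switching lemma, each of the at most $3/\varepsilon$ formulas has decision tree
depth at most $\ell$ except with probability $2^{-\ell}$. If they all do, let
$\tau$ evaluate them and output that largest $\theta$. Otherwise let $\tau=0$.
\end{proof}

An arbitrary choice of optimal strategies need not be stable under noise, so we
reward the prover for spreading out the verifier's queries. Let $H$ denote
Shannon entropy in nats. For a gate $G$ and $0\leq\kappa\leq1/\ln S$, define
\[
\Phi(X,u)=p_X(u)+\kappa H(w(X,u)),\qquad
f_G^\kappa(x)=\max_{X\in\mathcal{X}}\Phi(X,u(x)).
\]
These quantities lie in $[0,2]$, and $f_G^0=\omega_G$. Distributions on $S$
points at total variation distance $t$ have entropies that differ by at most
$t\ln S+2\sqrt t$. So \eqref{eq:bbbv} gives, for every $\varepsilon>0$,
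\begin{equation}\label{eq:modulus}
|\Phi(X,u)-\Phi(X,u')|\leq4(q^2\Delta)^{1/4}\leq\varepsilon+256\,q^2\Delta/\varepsilon^3 .
\end{equation}

\begin{lemma}\label{lem:stable}
For $\beta,\delta\in(0,1)$ there is $\gamma\in(0,\beta]$ with
$1/\gamma\leq\mathrm{poly}_h(q,\log(S/\delta),1/\beta)$ such that, for every
gate $G$ and every $\kappa$ as above,
\[
\Pr_x\bigl[\,\E_y|f_G^\kappa(y)-f_G^\kappa(x)|>\beta\,\bigr]\leq\delta ,
\]
where $y$ is obtained from $x$ by resampling each coordinate with probability
$\gamma$.
\end{lemma}

\begin{proof}
We prove the following claim by induction on $h$. For any
$\varepsilon,\delta'\in(0,1)$ there are $\lambda$ and $t$, with
$1/\lambda,t\leq\mathrm{poly}_h(q,\log(S/\delta'),1/\varepsilon)$, such that for
every $\kappa$ and every gate $G$ of depth at most $h$, a $\lambda$-restriction
determines a decision tree $\tau$ of depth at most $t$ with
$\Pr[\,|f_G^\kappa(x)-\tau(x)|>4\varepsilon\,]\leq\delta'$.

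Apply the claim for depth $h-1$ to the gates that precede $G$, with $\kappa=0$
and failure probability $\delta'/(2S)$, and compose the resulting trees with
$\phi$. Predecessors that are inputs are already trees of depth at most one,
which also covers the case $h=1$. We obtain a restriction and trees $\hat u_j$
of some depth $t'\geq1$ such that, except with probability $\delta'/2$,
\[
|\hat u_j(x)-u_j(x)|\leq\varepsilon^2/(16q)\quad\text{for every predecessor }j.
\]
When this holds, \eqref{eq:modulus} shows that
$\hat f(x)=\max_X\Phi(X,\hat u(x))$ is within $\varepsilon$ of $f_G^\kappa(x)$.

The function $\hat f$ on the restricted subcube is
$(1024\,q^2t'/\varepsilon^3,\varepsilon)$-witnessed. To see this, take a
maximizer $X$ at a point $x$, and let $W_i$ be $1/t'$ times the total weight
$w_j(X,\hat u(x))$ of the trees $\hat u_j$ that read coordinate $i$ on $x$. A
tree that reads no changed coordinate keeps its value. Hence
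$\Delta\leq4t'\sum_{i:\,y_i\neq x_i}W_i$ for the oracles $\hat u(x)$ and
$\hat u(y)$, and \eqref{eq:modulus} applies. Lemma~\ref{lem:switch} with
$\ell=\lceil\log_2(12/(\varepsilon\delta'))\rceil$ now proves the claim.

Use the claim with $\varepsilon=\beta/12$ and $\delta'=\varepsilon\delta/2$, and
put $\gamma=\varepsilon\lambda/t$. Generate $y$ by resampling each free
coordinate of $x$ with probability $\gamma/\lambda$. Then $(x,y)$ has the
required distribution, and both points are uniform in the subcube. For any
restriction and any $x$, we have $\tau(y)\neq\tau(x)$ with probability at most
$\varepsilon$. The event that $\tau$ errs by more than $4\varepsilon$ at $x$ or
at $y$ has probability at most $2\delta'$. For all but a $\delta$ fraction of
$x$, its conditional probability is therefore at most $\varepsilon$. For these
$x$ the expectation in the lemma is at most
$8\varepsilon+2\varepsilon+2\varepsilon=\beta$.
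\end{proof}

Now fix $\kappa>0$. For each gate $G$ and point $x$, choose a strategy $X_G(x)$
that attains $f_G^\kappa(x)$, and let $w_G(x)=w(X_G(x),u(x))$. Define the unit
vector
\[
s_G=\frac1{\sqrt2}\Bigl(\sqrt{w_G},\ \omega_G,\ \sqrt{1-\omega_G^2}\Bigr),
\]
where the first square root is taken entrywise.

\begin{lemma}\label{lem:strategy}
For $\alpha,\delta\in(0,1)$ there is $\gamma\in(0,\alpha]$ with
$1/\gamma\leq\mathrm{poly}_h(q,\log(S/\delta),1/\alpha,1/\kappa)$ such that
$\Pr_x[\,\|T_{1-\gamma}s_G(x)\|^2<1-\alpha\,]\leq\delta$ for every gate $G$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:stable} with failure probability $\delta/(2S)$ and a
parameter $\beta\leq\alpha$ to be chosen. For all but a $\delta$ fraction of
$x$, its bound holds for $f_G^\kappa$ and $\omega_G$ at every gate. Fix such an
$x$. Every node then has $\E_y|u_j(y)-u_j(x)|^2\leq20\beta$. Hence
$\Delta=\sum_jw_{G,j}(x)|u_j(y)-u_j(x)|^2$ has $\E_y\Delta\leq20\beta$.

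Let $X=X_G(x)$ and $w'=w(X,u(y))$. Pinsker's inequality gives
\[
H\bigl(\tfrac12(w'+w_G(y))\bigr)\geq\tfrac12H(w')+\tfrac12H(w_G(y))+\tfrac18\|w'-w_G(y)\|_1^2 .
\]
On the oracle $u(y)$, the average of $X$ and $X_G(y)$ does no better than
$X_G(y)$. Together with \eqref{eq:modulus}, this yields
\[
\kappa\|w'-w_G(y)\|_1^2\leq4\bigl(f_G^\kappa(y)-\Phi(X,u(y))\bigr)
\leq4|f_G^\kappa(y)-f_G^\kappa(x)|+16(q^2\Delta)^{1/4}.
\]
Also $\|w'-w_G(x)\|_1\leq2q\sqrt\Delta$. By Jensen's inequality,
$\E_y\|w_G(y)-w_G(x)\|_1=O\bigl(q\beta^{1/8}/\sqrt\kappa\bigr)$. Finally,
\[
1-\|T_{1-\gamma}s_G(x)\|^2\leq\E_y\|s_G(y)-s_G(x)\|^2
\leq\tfrac12\E_y\|w_G(y)-w_G(x)\|_1+\tfrac32\beta .
\]
This is at most $\alpha$ when $\beta$ is a small constant times
$(\alpha\sqrt\kappa/q)^8$.
\end{proof}

\subsection*{Passing to bounded independence}

For given $\gamma$ and $d$, associate with each point $x$ the linear functional
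\[
\mathcal{E}_x[f]=(T_{1-\gamma}f)^{\leq d}(x).
\]
It satisfies $\mathcal{E}_x[1]=1$. The next two lemmas show that, for $x$ drawn
from a distribution of bounded independence, it behaves like an average over
noisy copies of a typical point. In both, $\mu$ is any $2d$-wise independent
distribution, $\gamma\in(0,1)$, and $\alpha,\delta\in(0,1/4)$.

\begin{lemma}\label{lem:pseudo}
Let $\mathcal{U}$ be an $m$-dimensional space of complex functions on $\cube$,
and let $d$ exceed a suitable polynomial in $1/\gamma$ and
$\log(m/(\alpha\delta))$. There is a distribution $\xi$ on $\cube$ such that,
with probability at least $1-\delta$ over $x\sim\mu$, the functional
$(1-\alpha)\mathcal{E}_x+\alpha\E_\xi$ is nonnegative on $|f|^2$ for every
$f\in\mathcal{U}$.
\end{lemma}

\begin{proof}
List a basis of $\mathcal{U}$ as a vector-valued function $v$. As in
\cite{KW60}, choose $\xi$ to maximize $\det\E_\xi[vv^\dagger]$, and change the
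basis so that $\E_\xi[vv^\dagger]=I$. Differentiating the determinant in the
direction of a point mass gives $\|v(y)\|^2\leq m$ for every $y$. Apply
Corollary~\ref{cor:positive} to $g=vv^\dagger$ with error $\alpha\delta/m$. With
probability at least $1-\delta$ we get
$\mathcal{E}_x[vv^\dagger]\succeq-\alpha I$, which implies the lemma.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $s$ be a function from $\cube$ to real unit vectors with
$\Pr[\,\|T_{1-\gamma}s(x)\|^2<1-\alpha\,]\leq\delta$. If $d$ exceeds a suitable
polynomial in $1/\gamma$ and $\log(1/\delta)$, then
\[
\Pr_{x\sim\mu}\bigl[\,\|\mathcal{E}_x[s]\|<1-4\alpha\,\bigr]\leq250\,\delta/\alpha^2 .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:l4} gives a polynomial $C$ of degree at most
$r=O(\gamma^{-3/2}\log(1/\delta))$ with
$\|T_{1-\gamma}s-C\|_4\leq\sqrt\delta$. Let
\[
F(x)=\frac{1-\|C(x)\|^2}{\alpha},\qquad
g(x)=\min\Bigl\{1,\frac{1-\|T_{1-\gamma}s(x)\|^2}{\alpha}\Bigr\}.
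\]
Then $g$ takes values in $[0,1]$, and H\"older's inequality and the hypothesis
give $\|F-g\|_2\leq\delta_1$, where $\delta_1=4\sqrt\delta/\alpha$.

Take $\nu$ from Lemma~\ref{lem:extrapolate} for degree $2r$ and $\varepsilon=1$.
For $\sigma$ in its support, apply Theorem~\ref{thm:positive} to $g$ and to
$1-g$ with error $\sqrt\delta$. For $d$ as stated, each of $T_\sigma F$ and
$1-T_\sigma F$ has degree at most $d$ and is within $2\delta_1$ of a nonnegative
polynomial of degree at most $d$. By \eqref{eq:l2}, the distance $a_\sigma(x)$
from $T_\sigma F(x)$ to $[0,1]$ satisfies $\E_\mu a_\sigma^2\leq8\delta_1^2$.
Applying Lemma~\ref{lem:extrapolate} to $\sigma\mapsto T_\sigma F(x)-1/2$ gives
\[
|F(x)-\tfrac12|\leq1+2\int a_\sigma(x)\,d\nu(\sigma).
\]
Hence $F(x)\leq3$, and so $\|C(x)\|\geq1-3\alpha$, except with probability
$15\delta_1^2=240\,\delta/\alpha^2$ under $\mu$. The polynomial
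$\mathcal{E}_x[s]-C(x)$ has degree at most $d$ and $2$-norm at most
$\sqrt\delta$. By \eqref{eq:l2}, its length exceeds $\alpha$ with probability at
most $\delta/\alpha^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
We may assume $\delta<1/4$. Set
\[
\sqrt\alpha=\frac{\varepsilon}{8(300q)^h},\qquad \kappa=\frac{\sqrt\alpha}{\ln S},
\]
and take $\gamma\leq\alpha$ from Lemma~\ref{lem:strategy} with failure
probability $\delta\alpha^2/(500S)$. For each gate $G$ and point $y$, fix
isometries that realize $X_G(y)$ as in Proposition~\ref{prop:gw}, and a matrix
$Y_G(y)$ that satisfies \eqref{eq:dual} for the oracle $u(y)$. Let $\mathcal{U}$
be the span of the following functions of $y$, over all gates $G$.
\begin{enumerate}
\item Every monomial of degree at most $q$ in the $u_j$ and their conjugates,
multiplied by $1$, by an entry of $s_G$, or by a product of one entry from each
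of the isometries.
\item The entries of $\sqrt{X_G}$ and of $\sqrt{Y_G}$.
\item The square root of $p_{X_G(y)}(u(y))-\omega_G(y)+\sqrt\alpha$, which is
nonnegative because $\kappa H\leq\sqrt\alpha$.
\item The square roots of the nonnegative functions
$100(\omega_G-\theta)^2-|u_G-\phi(\theta)|^2$, for the multiples $\theta$ of
$\sqrt\alpha$ in $[0,1]$.
\end{enumerate}
The logarithm of its dimension is $O(q\log S+c^2+\log(1/\alpha))$. Choose $d$
large enough for Lemma~\ref{lem:pseudo}, with failure probability $\delta/2$,
and for Lemma~\ref{lem:transfer} at every gate. This $d$ obeys the bound in the
theorem. With probability at least $1-\delta$ over $x\sim\mu$, the conclusions
of both lemmas hold at all gates. Fix such an $x$ and let
$\pE=(1-\alpha)\mathcal{E}_x+\alpha\E_\xi$. This functional acts on the variable
$y$, and anything that depends only on $x$ is a constant.

For a vector-valued function $v$ with entries in $\mathcal{U}$, put
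$\sn{v}=(\pE\|v\|^2)^{1/2}$. This is the seminorm of a positive semidefinite
form, so it obeys the triangle inequality. We have
$\|\pE s_G\|\geq1-6\alpha$, and therefore
$\sn{s_G-\pE s_G}^2=1-\|\pE s_G\|^2\leq12\alpha$. Writing $b=\sqrt{w_G}$, we
obtain
\begin{equation}\label{eq:concentrated}
\sn{b-\pE b}\leq5\sqrt\alpha,\qquad\sn{\omega_G-\pE\omega_G}\leq5\sqrt\alpha .
\end{equation}

The hybrid argument remains valid for $\pE$. Let $X(y)$ be either a constant
strategy or $X_G(y)$, and apply \eqref{eq:hybrid} at each $y$ to the oracles
$u(x)$ and $u(y)$, in either order. The entries of $\psi$, $\psi'$, and each
$v_t$ belong to $\mathcal{U}$ by item~1. Thus
$\sn{\psi-\psi'}\leq\sum_t\sn{v_t}\leq q(\pE\Delta)^{1/2}$. The projection
$\Pi$ onto acceptance does not increase the seminorm, because
$\sn{v}^2=\sn{\Pi v}^2+\sn{(I-\Pi)v}^2$. Since $\sn{\psi}=\sn{\psi'}=1$, we
conclude that
\begin{equation}\label{eq:pseudohybrid}
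\bigl|\pE\,p_{X(y)}(u(y))-\pE\,p_{X(y)}(u(x))\bigr|\leq2q\,(\pE\Delta)^{1/2}.
\end{equation}

We prove by induction on $i$ that every node $j$ of depth at most $i$ satisfies
\[
\sn{u_j-u_j(x)}\leq3(300q)^i\sqrt\alpha .
\]
For an input, $\mathcal{E}_x[y_j]=(1-\gamma)x_j$, so
$\sn{y_j-x_j}^2\leq2(\gamma+2\alpha)\leq6\alpha$. Now let $G$ be a gate whose
predecessors satisfy the bound with right side $\zeta\geq\sqrt\alpha$.

First let $X$ be an optimal strategy for the oracle $u(x)$. The function
$\omega_G(y)-p_X(u(y))$ equals $\|\sqrt{Y_G(y)}\sqrt X\|_2^2$, so $\pE$ is
nonnegative on it by item~2. Use \eqref{eq:pseudohybrid} with the constant
weights $w(X,u(x))$, for which $\pE\Delta\leq\zeta^2$. This gives
\[
\pE\,\omega_G\geq\omega_G(x)-2q\zeta .
\]

Next, $\pE X_G$ lies in $\mathcal{V}$, has trace one, and is positive
semidefinite by item~2. It is therefore a strategy, and
$\omega_G(x)\geq\pE\,p_{X_G(y)}(u(x))$ by linearity. Use
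\eqref{eq:pseudohybrid} with the weights $w_G(y)$. Put $a_j=u_j-u_j(x)$ and
$\bar b=\pE b$, and note that $\|\bar b\|\leq1$. Then
\[
(\pE\Delta)^{1/2}=\sn{(b_ja_j)_j}
\leq\sn{(\bar b_ja_j)_j}+\sn{((b_j-\bar b_j)a_j)_j}\leq\zeta+10\sqrt\alpha .
\]
For the last term we split $a_j$ into its two terms, each of modulus one, and
used \eqref{eq:concentrated}. Together with item~3, this gives
\[
\omega_G(x)\geq\pE\,\omega_G-\sqrt\alpha-2q(\zeta+10\sqrt\alpha).
\]
The two estimates show that
\begin{equation}\label{eq:close}
|\pE\,\omega_G-\omega_G(x)|\leq2q\zeta+21q\sqrt\alpha .
\end{equation}
By \eqref{eq:concentrated}, $\sn{\omega_G-\omega_G(x)}\leq2q\zeta+26q\sqrt\alpha$.
Choose $\theta$ as in item~4 within $\sqrt\alpha$ of $\omega_G(x)$. Then
\[
\sn{u_G-u_G(x)}\leq10\sn{\omega_G-\theta}+10\sqrt\alpha
\leq20q\zeta+280q\sqrt\alpha\leq300q\zeta ,
\]
which completes the induction.

Let $P(x)=\mathcal{E}_x[\omega_G]$ for the gate in the theorem. By
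\eqref{eq:close} and the definition of $\pE$,
\[
|P(x)-\omega_G(x)|\leq\frac{3(300q)^h\sqrt\alpha+\alpha}{1-\alpha}\leq\varepsilon .
\]
This is the first assertion. We also have $\E_\mu P=\E\,\omega_G$ and
$\E_\mu P^2\leq1$. By Cauchy--Schwarz, the exceptional points contribute at most
$2\sqrt\delta$ to $\E_\mu|P-\omega_G|$, which proves the second.
\end{proof}

\subsection*{Application to the hierarchy}

A definition of the $\cl{QMA}$ hierarchy must say what happens to queries that
violate a promise. We use the following convention.

\begin{definition}\label{def:qmah}
A \emph{phase oracle} for a promise problem $B$ returns $-1$ on yes-instances,
$1$ on no-instances, and any numbers of modulus one elsewhere. A promise problem
is in $\cl{QMA}^B$ if it has a polynomial-time verifier with two properties.
Each yes-instance has one witness that is accepted with probability at least
$2/3$ under every phase oracle for $B$. On each no-instance, every witness is
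accepted with probability at most $1/3$ under every phase oracle for $B$. Level
one of the hierarchy is $\cl{QMA}$, and level $i+1$ is the union of
$\cl{QMA}^B$ over all $B$ in level $i$. The class $\cl{QMAH}$ consists of the
languages in some level. In $\cl{QMAH}^O$, all verifiers may also query $O$.
\end{definition}

This hierarchy contains the one defined with language oracles. It is contained
in the one defined by requiring correctness for every Boolean completion of the
promise, as in \cite{AIK22}. We do not know whether the three coincide.

\begin{theorem}
$\almost{QMAH}=\cl{QMAH}$.
\end{theorem}

\begin{proof}
One containment is trivial. Let $L\in\almost{QMAH}$. A list of verifiers
$V_1,\ldots,V_h$ and an input of length $n$ define a proof circuit of depth $h$
and size $2^{\mathrm{poly}(n)}$ on the bits of $O$. It has one gate for each
verifier and each string on which that verifier may be called. If the verifiers
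witness $L\in\cl{QMAH}^O$, then by induction the gates at each level form a
phase oracle for the promise problem at that level. The top gate then has value
at least $2/3$ on inputs in $L$ and at most $1/3$ on other inputs.

The density argument of Theorem~\ref{thm:almost} gives one list for which this
holds with probability at least $0.99$. Replace $O$ by the hash function used in
that proof, with polynomial independence supplied by Theorem~\ref{thm:circuit}.
Averaged over the key, the top value is at least $0.6$ on inputs in $L$ and at
most $0.4$ on other inputs.

Let $B_i$ be the following unrelativized promise problem. Given a key, a gate
$G$ at level $i$, a threshold $\theta$, and $m$ in unary, decide whether
$\omega_G\geq\theta+1/m$ or $\omega_G\leq\theta$. We claim that $B_i$ is in
level $i$. The verifier runs $V_i$, computes the hash function itself, and
simulates a query to a gate $j$ at level $i-1$ as follows. Divide $[1/3,2/3]$
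into $m'$ equal intervals. For each interval, use a Hadamard test on $B_{i-1}$
to ask whether $\omega_j$ lies above or below it. Apply the phase $e^{i\pi/m'}$
if the answer is ``above'', and undo the test. Inverse queries use the conjugate
phase. At most one of these questions violates the promise, and its effect is
within $\pi/m'$ of the identity. The simulation is therefore within $2\pi/m'$ of
the phase $\phi(\omega_j)$, for every phase oracle. Taking $m'=100qm$ and
amplifying by repetition proves the claim.

Finally, choose a random key and a random $\theta\in\{0,0.01,\ldots,0.99\}$, and
ask $B_h$ about the top gate with $m=100$. The answer is yes with probability
within $0.02$ of the average top value. Repetition places $L$ in level $h+1$.
\end{proof}

\section{Open questions}
\label{sec:open}

\begin{itemize}
\item
Does bounded independence fool $\cl{QMA}(2)$? Our proofs use the semidefinite
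description of a single prover, and do not apply to unentangled provers.

\item
What is the least independence that suffices in Theorem~\ref{thm:qip}? In
Theorem~\ref{thm:circuit}, can the exponent be made linear in the depth, as it
is for $\cl{AC}^0$?

\item
Do unitary designs replace Haar-random unitary oracles in the same way, when the
prover has a complete description of the unitary?
\end{itemize}

\begin{thebibliography}{BBCMW01}
\small

\bibitem[AB24]{AB24}
A.~Agarwal and S.~Ben-David. Oracle separations for the quantum-classical
polynomial hierarchy. Preprint, 2024.

\bibitem[AIK22]{AIK22}
S.~Aaronson, D.~Ingram, and W.~Kretschmer. The acrobatics of BQP. \emph{CCC},
2022.

\bibitem[Baz09]{Baz09}
L.~Bazzi. Polylogarithmic independence can fool DNF formulas. \emph{SIAM J.
Comput.} 38, 2009.

\bibitem[BBBV97]{BBBV97}
C.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and weaknesses
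of quantum computing. \emph{SIAM J. Comput.} 26, 1997.

\bibitem[BBCMW01]{BBCMW01}
R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de Wolf. Quantum lower bounds
by polynomials. \emph{J. ACM} 48, 2001.

\bibitem[BG81]{BG81}
C.~Bennett and J.~Gill. Relative to a random oracle $A$,
$\cl{P}^A\neq\cl{NP}^A\neq\text{co-}\cl{NP}^A$ with probability 1. \emph{SIAM J.
Comput.} 10, 1981.

\bibitem[BHK+16]{BHK+16}
B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra, and A.~Potechin. A
nearly tight sum-of-squares lower bound for the planted clique problem.
\emph{FOCS}, 2016.

\bibitem[Bra10]{Bra10}
M.~Braverman. Polylogarithmic independence fools $\cl{AC}^0$ circuits. \emph{J.
ACM} 57, 2010.

\bibitem[CCG+94]{CCG+94}
R.~Chang, B.~Chor, O.~Goldreich, J.~Hartmanis, J.~H{\aa}stad, D.~Ranjan, and
P.~Rohatgi. The random oracle hypothesis is false. \emph{J. Comput. Syst. Sci.}
49, 1994.

\bibitem[DGRT22]{DGRT22}
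M.~Dall'Agnol, T.~Gur, S.~Roy Moulik, and J.~Thaler. Quantum proofs of
proximity. \emph{Quantum} 6, 2022.

\bibitem[EI20]{EI20}
A.~Eskenazis and P.~Ivanisvili. Polynomial inequalities on the Hamming cube.
\emph{Probab. Theory Related Fields} 178, 2020.

\bibitem[GW07]{GW07}
G.~Gutoski and J.~Watrous. Toward a general theory of quantum games.
\emph{STOC}, 2007.

\bibitem[H{\aa}s86]{Has86}
J.~H{\aa}stad. Almost optimal lower bounds for small depth circuits.
\emph{STOC}, 1986.

\bibitem[JJUW11]{JJUW11}
R.~Jain, Z.~Ji, S.~Upadhyay, and J.~Watrous. QIP $=$ PSPACE. \emph{J. ACM} 58,
2011.

\bibitem[KL26]{KL26}
P.~Kothari and A.~Lin. Exponential lower bounds on semidefinite programming
relaxations for CSPs. arXiv:2612.02300, 2026.

\bibitem[KW60]{KW60}
J.~Kiefer and J.~Wolfowitz. The equivalence of two extremum problems.
\emph{Canad. J. Math.} 12, 1960.

\bibitem[Liu26]{Liu26}
Y.~Liu. Two messages suffice for quantum interactive proof systems.
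arXiv:2611.31236, 2026.

\bibitem[LMN93]{LMN93}
N.~Linial, Y.~Mansour, and N.~Nisan. Constant depth circuits, Fourier transform,
and learnability. \emph{J. ACM} 40, 1993.

\bibitem[LRS15]{LRS15}
J.~Lee, P.~Raghavendra, and D.~Steurer. Lower bounds on the size of semidefinite
programming relaxations. \emph{STOC}, 2015.

\bibitem[MN14]{MN14}
M.~Mendel and A.~Naor. Nonlinear spectral calculus and super-expanders.
\emph{Publ. Math. IH\'ES} 119, 2014.

\bibitem[MW05]{MW05}
C.~Marriott and J.~Watrous. Quantum Arthur-Merlin games. \emph{Comput.
Complexity} 14, 2005. arXiv:cs/0506068.

\bibitem[NW94]{NW94}
N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.}
49, 1994.

\bibitem[RT22]{RT22}
R.~Raz and A.~Tal. Oracle separation of BQP and PH. \emph{J. ACM} 69, 2022.

\bibitem[Sha92]{Sha92}
A.~Shamir. IP $=$ PSPACE. \emph{J. ACM} 39, 1992.

\bibitem[Wei79]{Wei79}
F.~Weissler. Two-point inequalities, the Hermite semigroup, and the
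Gauss-Weierstrass semigroup. \emph{J. Funct. Anal.} 32, 1979.

\bibitem[Zha12]{Zha12}
M.~Zhandry. Secure identity-based encryption in the quantum random oracle model.
\emph{CRYPTO}, 2012.

\end{thebibliography}

\end{document}
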